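\documentclass[a4paper,10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,esint}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\per}{\mathrm{per}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\epsF}{\varepsilon_{\rm F}}
\newcommand{\epsM}{\varepsilon_{\rm M}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\gj}{\mathfrak{j}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

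\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{A derivation of the macroscopic Maxwell equations\\ for crystals in strong fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the macroscopic Maxwell equations in a crystal from the nonlinear Hartree dynamics of its electrons, coupled to the classical electromagnetic field. The crystal is a finite sample of general shape with smeared nuclei. It may be an insulator or a metal, and it starts from its ground state. The applied field has arbitrary strength in atomic units. When the size of the sample, the wavelength and the speed of light tend to infinity at the same rate, the fields converge on every finite time interval. The limiting constitutive law is nonlinear and has memory: it is computed, at each macroscopic point, from a periodic Hartree equation. This justifies the multiscale model used to simulate intense laser pulses in solids, in the absence of exchange-correlation. The same proof gives a nonlinear Maxwell-Gauss equation in the electrostatic case. For insulators, the linearization of the law is the Adler-Wiser permittivity obtained by Canc\`es and Stoltz.
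\end{abstract}

\section{Introduction}

Light in a solid is described by Maxwell's equations together with a constitutive law, which gives the current in terms of the electric field. For weak fields this law is linear. It is then encoded in a frequency-dependent permittivity, which in the random phase approximation is given by the Adler-Wiser formula~\cite{Adler,Wiser}. Ultrashort laser pulses produce fields comparable to those inside an atom, and the law is then strongly nonlinear. In both situations, one would like to deduce the macroscopic equations and the constitutive law from the quantum dynamics of the electrons.

The simplest self-consistent model for this purpose is the time-dependent Hartree model. The electrons are described by a density matrix $0\le\gamma(t)\le 1$, which evolves according to
\[
\ri\frac{d\gamma}{dt}=\Big[\frac12(-\ri\nabla+A)^2+\phi,\gamma\Big].
\]
The potentials $(A,\phi)$ solve the vacuum Maxwell equations, whose sources are the electrons, the nuclei and an applied current. In atomic units the speed of light $c$ is large. A wave whose frequency is that of an electronic transition therefore has a wavelength of about $c$ lattice spacings. The regime of optics is thus the one where the wavelength, the size of the sample and $c$ are all of order $\eps^{-1}$, with $\eps\ll1$, while times are of order one.

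\medskip

The rigorous results known to us concern the electrostatic model ($A=0$) for insulators in weak fields. Canc\`es and Lewin~\cite{CL} derived the static permittivity. Canc\`es and Stoltz~\cite{CS} constructed the dynamics of a local defect and obtained a frequency-dependent Maxwell-Gauss equation. To do so they dropped the nonlinear part of the response and considered only frequencies below the band gap; see \cite[Section~4.2]{CS} for a discussion of these restrictions. E, Lu and Yang~\cite{ELY} obtained the full linear Maxwell system from time-dependent density functional theory by a formal expansion, and left its justification open. For strong fields, Yabana, Sugiyama, Shinohara, Otobe and Bertsch~\cite{Yabana}, building on~\cite{BIRY}, proposed a multiscale model which is now widely used in simulations. It attaches to each macroscopic point a periodic crystal, driven by the local value of the vector potential. We are not aware of any derivation of this model. Among related mathematical works, \cite{CFLS} treats non-interacting electrons in a prescribed uniform field, \cite{Cao} homogenizes an effective-mass Maxwell-Schr\"odinger system with given material coefficients, and \cite{DS} studies the Cauchy problem for macroscopic models of Maxwell-Bloch type.

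\medskip

Our main result (Theorem~\ref{thm:main}) is that the Maxwell-Hartree dynamics of a crystal occupying $\eps^{-1}\Omega$, started from its ground state, converges to the solution of
\[
\partial_t^2a+\curl\curl a=-4\pi\big(1_\Omega J[a]+J_\ext\big).
\]
Here $\partial_ta$ is the macroscopic electric field, and $J[a](t,X)$ is the mean current of the perfect crystal driven by the uniform potential $a(\cdot,X)$. This is the model of~\cite{Yabana} without exchange-correlation. The theorem requires no smallness of the field, no band gap and no regularity of the limit. It holds on every finite time interval, for any bounded open set $\Omega$ whose boundary has measure zero, and it also identifies the microscopic field, charge and current in each cell. The electrostatic model is covered as well. The weak-field limit of the law is a permittivity which is analytic in the upper half-plane of frequencies, and which extends that of~\cite{CS}.

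The proof uses a relative energy, in the tradition of~\cite{Dafermos,Brenier,Serfaty}. The usual form of this method needs an $L^\infty$ bound on the limit, which cannot be expected here since electric fields are typically singular at the edges of a sample. We avoid it by using Galilean invariance twice. In the periodic problem, the Kramers-Henneberger frame~\cite{Henneberger} gives estimates which are independent of the driving field. In the microscopic problem, we measure the energy relative to the local drift of the electrons, in a gauge which is transported by this drift. The resulting Gronwall constant does not depend on the field.

We do not treat point nuclei, spin or exchange-correlation, and we give no rate of convergence. The argument works on bounded time intervals. It therefore bypasses, and does not settle, the question of dispersive estimates raised in~\cite{CS}.

\medskip

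Section~\ref{sec:static} describes the ground states of perfect and finite crystals. Section~\ref{sec:cell} constructs the constitutive law and computes its linearization. The microscopic dynamics and its macroscopic limit are the subject of Section~\ref{sec:dynamics}. All proofs are given in Section~\ref{sec:proofs}.

\section{Ground states of the Hartree model}
\label{sec:static}

We use atomic units, count the charge of the electrons as positive, and set $p=-\ri\nabla$. It is convenient to work with square roots of density matrices. Let $\gh=L^2(\R^3)$, with inner product $(\cdot,\cdot)$, antilinear in the first argument, and norm $|\cdot|$. If $\gamma=\kappa\kappa^*$, we identify $\kappa$ with the $\gh$-valued function $u(x)=\kappa(x,\cdot)$. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the inner product and the norm of $L^2(\R^3)$, for scalar, vector or $\gh$-valued functions. Thus $\|u\|$ is the Hilbert-Schmidt norm of $\kappa$, the density of $\gamma$ is $\rho_\gamma=|u|^2$, and $\Tr(-\Delta\gamma)=\|\nabla u\|^2$. Letting an operator act on $u$ in the variable $x$ amounts to multiplying $\kappa$ on the left.

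\subsection{Perfect crystals}

Let $\cR$ be a lattice of $\R^3$ with unit cell $\Gamma$, and let $\fint$ denote the average over $\Gamma$. The nuclei are described by a function $0\le m_0\in C_c^\infty(\R^3)$ whose integral is an integer $Z\ge1$. We set
\[
m=\sum_{\ell\in\cR}m_0(\cdot-\ell),\qquad n=\fint m=\frac{Z}{|\Gamma|}.
\]
For periodic $f$, let $\cG f$ be the periodic solution with mean zero of $-\Delta\cG f=4\pi(f-\fint f)$. The ground state of the perfect crystal is a periodic projector $P$, with density $\rho_\per$, such that
\begin{equation}\label{eq:scf}
P=1_{(-\infty,\epsF]}(H),\qquad H=-\frac12\Delta+V_\per,\qquad V_\per=\cG(\rho_\per-m),\qquad\fint\rho_\per=n,
\end{equation}
for some $\epsF\in\R$; see \cite{CLL}, \cite[Theorem~1]{CDL} and \cite[Section~2.1]{CS}. We only use this equation and the fact that $H$ has no eigenvalues~\cite{Thomas}. By elliptic regularity, $V_\per$ is smooth. The Fermi level $\epsF$ may belong to the spectrum of $H$.

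Let $H^k_\#$ be the space of $\psi\in H^k_{\rm loc}(\R^3,\gh)$ such that $\psi(y+\ell)=\psi(y)(\cdot-\ell)$ for all $\ell\in\cR$. Its norm is the $H^k$ norm computed with $\fint$, and $L^2_\#=H^0_\#$. These functions are the kernels of periodic operators, and $L^2_\#$ carries the Hilbert-Schmidt norm per unit volume. Translations and $\rme^{\ri t\Delta/2}$ are unitary on $H^k_\#$, and the Sobolev and product inequalities hold as on a torus. The kernel $\psi_\per$ of $P$ belongs to every $H^k_\#$, since each Bloch fiber of $P$ is spanned by a bounded number of eigenfunctions, which are uniformly smooth.

\subsection{Finite crystals}

Let $\Omega\subset\R^3$ be a nonempty bounded open set with $|\partial\Omega|=0$. The finite crystal has nuclear density and energy
\[
m_\eps=\sum_{\ell\in\cR\cap\eps^{-1}\Omega}m_0(\cdot-\ell),\qquad
\cE_\eps(\gamma)=\frac12\Tr(-\Delta\gamma)+\frac1{8\pi}\|E_\gamma\|^2,\qquad E_\gamma=-\nabla\big((\rho_\gamma-m_\eps)\star|\cdot|^{-1}\big).
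\]
Let $I_\eps$ be the infimum of $\cE_\eps$ over the neutral states, that is, those with $0\le\gamma\le1$ and $\Tr\gamma=\int m_\eps$. We call $(\gamma_\eps)$ a family of \emph{asymptotic ground states} if the $\gamma_\eps$ are neutral and
\[
\cE_\eps(\gamma_\eps)\le I_\eps+o(\eps^{-3}).
\]
Exact minimizers, which exist by~\cite{Solovej}, are an example. We denote by $u^0_\eps\in H^1(\R^3,\gh)$ the kernel of $\sqrt{\gamma_\eps}$.

A \emph{cut-off} is a function $\chi\in C_c^\infty(\Omega,[0,1])$ such that $\eta=\sqrt{1-\chi^2}$ is smooth. We write $\chi_\eps(x)=\chi(\eps x)$, $\eta_\eps(x)=\eta(\eps x)$ and $\sigma(\chi)=|\Omega\setminus\{\chi=1\}|$. There are cut-offs with arbitrarily small $\sigma(\chi)$. The next result is a form of the thermodynamic limit of~\cite{CLL}, in the norm that the dynamics requires.

\begin{proposition}\label{prop:gs}
Let $(\gamma_\eps)$ be asymptotic ground states. Then $\cE_\eps(\gamma_\eps)=O(\eps^{-3})$. Moreover, there is a function $\omega_0$, with $\omega_0(\sigma)\to0$ as $\sigma\to0$, such that for every cut-off with $\sigma(\chi)\le1$,
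\[
\limsup_{\eps\to0}\ \eps^3\Big(\|u^0_\eps-\chi_\eps\psi_\per\|_{H^1}^2+\|E_{\gamma_\eps}+\nabla(\chi_\eps^2V_\per)\|^2\Big)\le\omega_0(\sigma(\chi)).
\]
\end{proposition}

\section{Response to a uniform electric field}
\label{sec:cell}

\subsection{The nonlinear constitutive law}

Given a path $a\in L^1((0,T),\R^3)$, consider the cell problem
\begin{equation}\label{eq:cell}
\ri\partial_t\psi=\Big(\frac12p^2+a(t)\cdot p+V\Big)\psi,\qquad V=\cG(|\psi|^2-m),\qquad\psi(0)=\psi_\per .
\end{equation}
The Hamiltonian differs from $\frac12(p+a)^2+V$ by a scalar. Hence \eqref{eq:cell} describes the perfect crystal in the uniform electric field $da/dt$. We denote the solution by $\psi[a]$, its potential by $V[a]$, and we set
\[
\varrho[a]=|\psi|^2,\qquad\gj[a]=\re\big(\psi,(p+a)\psi\big),\qquad J[a](t)=\fint\gj[a](t,y)\,dy .
\]

\begin{proposition}\label{prop:cell}
Let $T>0$ and $k\ge2$. Equation~\eqref{eq:cell} has a unique solution in $C^0([0,T],H^k_\#)$, and it depends smoothly on $a\in L^1(0,T)$. There is a constant $C$, independent of the paths $a$ and $a'$, such that for $t\le T$,
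\begin{equation}\label{eq:cellbounds}
\|\psi[a](t)\|_{H^k_\#}\le C,\qquad\|\psi[a](t)-\psi[a'](t)\|_{H^k_\#}\le C\int_0^t|a-a'|\,ds .
\end{equation}
In addition, $J[0]=0$, $|J[a]-na|\le C$ and
\begin{equation}\label{eq:Lip}
|J[a](t)-J[a'](t)|\le n|a(t)-a'(t)|+C\int_0^t|a-a'|\,ds .
\end{equation}
\end{proposition}

\subsection{Linear response and the Adler-Wiser formula}

Let $P^\perp=1-P$, and let $\mathcal K\subset L^2_\#$ be the subspace of operators satisfying $X=P^\perp XP$. The operator $\Lambda X=HX-XH$ is self-adjoint and non-negative on $\mathcal K$. For $k\in\mathbb C^3$, and for periodic $f$ with mean zero and norm $(\fint|f|^2)^{1/2}$, we define two bounded maps into $\mathcal K$ by
\[
\cQ k=P^\perp(k\cdot\nabla)P,\qquad\cT f=P^\perp(\cG^{1/2}f)P .
\]
For $\im\omega>0$, we set $S_\omega=(\Lambda^2-\omega^2)^{-1}$, $C_\omega=1+2\cT^*\Lambda S_\omega\cT$ and
\begin{equation}\label{eq:epsM}
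\epsM(\omega)=1-\frac{4\pi}{\omega^2}\big(n-2\cQ^*\Lambda S_\omega\cQ\big)-16\pi\,\cQ^*S_\omega\cT\,C_\omega^{-1}\,\cT^*S_\omega\cQ .
\end{equation}
The Fourier-Laplace transform is $\widehat f(\omega)=\int_0^\infty f(t)\rme^{\ri\omega t}dt$.

\begin{proposition}\label{prop:linear}
The $3\times3$ matrix $\epsM(\omega)$ is well defined and analytic for $\im\omega>0$. There is a continuous, exponentially bounded matrix-valued function $K$ such that, for all $a\in L^1(0,T)$,
\[
\lim_{\lambda\to0}\lambda^{-1}J[\lambda a](t)=J_1[a](t):=na(t)+\int_0^tK(t-s)a(s)\,ds,
\]
and $1-4\pi\omega^{-2}\big(n+\widehat K(\omega)\big)=\epsM(\omega)$ when $\im\omega$ is large enough. If $\epsF$ lies in a spectral gap of $H$ of width $g$, then
\begin{equation}\label{eq:AW}
\epsM(\omega)=1+8\pi\cQ^*\Lambda^{-1}S_\omega\cQ-16\pi\,\cQ^*S_\omega\cT\,C_\omega^{-1}\,\cT^*S_\omega\cQ .
\end{equation}
This expression extends to $\omega\in(-g,g)$, where it is the permittivity of \cite[Section~5.11]{CS}.
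\end{proposition}

Since $J[a]-na$ is bounded, the law $J$ is linear only if $J[a]=na$, in which case $\epsM=1-4\pi n/\omega^2$. By~\eqref{eq:AW}, this never happens for an insulator.

\section{Nonlinear Maxwell-Hartree dynamics}
\label{sec:dynamics}

\subsection{The microscopic model}

The crystal is driven by an arbitrary applied current $J_\ext\in C_c^\infty((0,\infty)\times\R^3,\R^3)$. This may be, for instance, an antenna which sends a light pulse onto the sample. The associated charge is $\nu(t)=-\int_0^t\dv J_\ext\,ds$. In microscopic variables, these sources read
\[
j_\ext(t,x)=J_\ext(t,\eps x),\qquad\nu_\eps(t,x)=\eps\nu(t,\eps x).
\]
They produce fields of order one. We write $p_A=p+A$, so that $A$ is $-1/c$ times the usual vector potential. In the Coulomb gauge $\dv A=0$, the equations are
\begin{gather}
\ri\partial_tu=\frac12p_A^2u+\phi u,\qquad\phi=(\rho-m_\eps+\nu_\eps)\star|\cdot|^{-1},\label{eq:schr}\\
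\partial_tE-c\curl B=-4\pi(j+j_\ext),\label{eq:ampere}
\end{gather}
where
\[
\rho=|u|^2,\qquad j=\re(u,p_Au),\qquad E=\partial_tA-\nabla\phi,\qquad B=-c\curl A .
\]
The initial conditions are $u(0)=u^0_\eps$ and $A(0)=\partial_tA(0)=0$. We treat two cases at the same time.
\begin{itemize}
\item[(M)] \emph{Maxwell-Hartree dynamics}: $c=\eps^{-1}$. In this case we set $\Pi=1$.
\item[(H)] \emph{Hartree dynamics}: $A=0$, $B=0$, and all terms containing $c$ or $c^{-1}$ are omitted. Equation~\eqref{eq:ampere} is only tested against gradients; in this form it follows from charge conservation. In this case $\Pi$ is the orthogonal projector of $L^2(\R^3,\R^3)$ onto gradients.
\end{itemize}
Case (H) is the equation studied in~\cite{CS}, for a finite sample. The energy is
\[
\cE(t)=\frac12\|p_Au\|^2+\frac1{8\pi}\big(\|E\|^2+\|B\|^2\big).
\]

A distributional solution with $u,A\in L^\infty_{\rm loc}(\R_+,H^1)$ and $\partial_tA\in L^\infty_{\rm loc}(\R_+,L^2)$ has $\partial_tu$ and $\partial_tE$ in $L^\infty_{\rm loc}(\R_+,H^{-1})$. Consequently $u$, $p_Au$, $E$ and $B$ are weakly continuous in time with values in $L^2$, the norm $\|u(t)\|$ is constant, and $\partial_t\rho+\dv j=0$.

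\begin{definition}\label{def:adm}
Such a solution is \emph{admissible} if, for all $0\le t\le T<\infty$,
\begin{equation}\label{eq:energy}
\cE(t)\le\overline\cE(t):=\cE(0)-\int_0^t\!\!\int j_\ext\cdot E,
\end{equation}
and if, for every $b\in C_c^\infty([0,T]\times\R^3,\R^3)$ with $b(0)=0$,
\begin{multline}\label{eq:momentum}
\bigg|\int b(t)\cdot j(t)-\int_0^t\!\!\int\Big(\partial_tb\cdot j-\frac14\rho\,\Delta\dv b+b\cdot\big((m_\eps-\nu_\eps)E-c^{-1}j_\ext\times B\big)\Big)\bigg|\\
\le\Big(c^{-1}\|b(t)\|_\infty+\int_0^t\big(2\|\nabla b\|_\infty+c^{-1}\|\partial_tb\|_\infty\big)ds\Big)\sup_{[0,T]}\overline\cE .
\end{multline}
\end{definition}

Inequality~\eqref{eq:momentum} is the local balance of momentum, in which the stress tensor and the momentum of the field have been bounded by the energy. Smooth solutions of finite energy satisfy both conditions; see~\eqref{eq:stress}. Weak solutions of Maxwell-Schr\"odinger systems were constructed in~\cite{GNS,Kieffer}. We include a proof of existence because we need~\eqref{eq:momentum}.

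\begin{proposition}\label{prop:exist}
For every $\eps>0$, there is an admissible solution on $\R_+$.
\end{proposition}

Uniqueness of admissible solutions plays no role in what follows.

\subsection{Macroscopic limit}

The macroscopic variable is $X=\eps x$. For a field $a(t,X)$, we write $J[a](t,X)=J[a(\cdot,X)](t)$. The macroscopic equation is
\begin{equation}\label{eq:macro}
\partial_t^2a+\curl\curl a=-4\pi\Pi\big(1_\Omega J[a]+J_\ext\big),\qquad a(0)=\partial_ta(0)=0 .
\end{equation}

\begin{proposition}\label{prop:macro}
Equation~\eqref{eq:macro} has a unique solution $a\in C^1(\R_+,L^2)$ with $\curl a\in C^0(\R_+,L^2)$. It satisfies $\Pi a=a$.
\end{proposition}

We define the macroscopic fields by
\[
\sE=\partial_ta,\qquad\sB=-\curl a,\qquad\sD=\sE+4\pi1_\Omega\int_0^tJ[a]\,ds .
\]
In case (M), equation~\eqref{eq:macro} is the Maxwell system
\begin{equation}\label{eq:Maxwell}
\partial_t\sD-\curl\sB=-4\pi J_\ext,\qquad\partial_t\sB+\curl\sE=0,\qquad\dv\sD=4\pi\nu,\qquad\dv\sB=0 .
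\end{equation}
In case (H), it is the Maxwell-Gauss equation $\dv\sD=4\pi\nu$ with $\curl\sE=0$. These equations hold in the sense of distributions on $\R^3$, so they contain the transmission conditions at $\partial\Omega$.

For $X\in\Omega$, let $V(t,X,y)$, $\varrho(t,X,y)$ and $\gj(t,X,y)$ be the potential, density and current of the cell problem driven by $a(\cdot,X)$. For $X\notin\Omega$ we set them to zero. We can now state the main result.

\begin{theorem}\label{thm:main}
Consider case {\rm(M)} or case {\rm(H)}. Let $(\gamma_\eps)$ be asymptotic ground states, and let $E_\eps,B_\eps,\rho_\eps,j_\eps$ be the fields, density and current of any corresponding admissible solutions. Then, for every $T>0$, as $\eps\to0$,
\begin{gather*}
\sup_{0\le t\le T}\eps^3\int_{\R^3}\Big(\big|E_\eps(t,x)-\sE(t,\eps x)+\nabla_yV(t,\eps x,x)\big|^2+\big|B_\eps(t,x)-\sB(t,\eps x)\big|^2\Big)dx\longrightarrow0,\\
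\sup_{0\le t\le T}\eps^3\int_{\R^3}\Big(\big|\rho_\eps(t,x)-\varrho(t,\eps x,x)\big|+\big|j_\eps(t,x)-\gj(t,\eps x,x)\big|\Big)dx\longrightarrow0 .
\end{gather*}
In particular, for every $t\ge0$, $E_\eps(t,\cdot/\eps)\to\sE(t)$ weakly in $L^2$, $B_\eps(t,\cdot/\eps)\to\sB(t)$ strongly in $L^2$, and $j_\eps(t,\cdot/\eps)\to1_\Omega J[a](t)$ in the sense of distributions.
\end{theorem}

Linear optics is recovered by letting the amplitude of the source tend to zero afterwards.

\begin{corollary}\label{cor:weak}
Let $\sE_\lambda,\sB_\lambda,\sD_\lambda$ be the macroscopic fields generated by $\lambda J_\ext$. As $\lambda\to0$, the fields $\lambda^{-1}(\sE_\lambda,\sB_\lambda,\sD_\lambda)$ converge in $C^0([0,T],L^2)$ for every $T$. The limit solves \eqref{eq:Maxwell} in case {\rm(M)}, and the Maxwell-Gauss equation in case {\rm(H)}, with the linear law
\[
\widehat\sD(\omega)=\big(1_\Omega\,\epsM(\omega)+1_{\R^3\setminus\Omega}\big)\widehat\sE(\omega)\qquad\text{for $\im\omega$ large enough}.
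\]
\end{corollary}

No restriction is imposed on the spectrum of the signal, so frequencies above the band gap are included.

\section{Proofs}
\label{sec:proofs}

\subsection{Proof of Proposition~\ref{prop:gs}}

In this proof, $V=V_\per$, $\sigma=\sigma(\chi)$, and $C$ is independent of $\chi$ and $\eps$. We take $\eps$ so small that $m_\eps=m$ on the support of $\chi_\eps$. We use repeatedly that $\eps^3\int F(\eps x)f(x)\,dx\to\int F\fint f$ for $F\in C_c^0$ and periodic $f\in L^1_{\rm loc}$. Let
\[
e_\per=\fint\Big(\frac12|\nabla\psi_\per|^2+\frac1{8\pi}|\nabla V|^2\Big).
\]

\paragraph{Upper bound.}
Let $G=\eta_\eps\sqrt{m_\eps}$, so that $G^2=m_\eps-\chi_\eps^2m$. Since $m_\eps\ge0$ has uniformly bounded second derivatives, $\sqrt{m_\eps}$ is uniformly Lipschitz. As $|\partial\Omega|=0$, it follows that $\limsup\eps^3\|G\|_{H^1}^2\le C\sigma$. Choose an even, compactly supported function $f$ with $0\le f\le(2\|m\|_\infty)^{-1}$ and $\int f=(2\pi)^3$, and set
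\[
\gamma=\chi_\eps P\chi_\eps+(1+\lambda_\eps)\,Gf(p)G .
\]
Then $\rho_\gamma-m_\eps=\chi_\eps^2(\rho_\per-m)+\lambda_\eps G^2$. We choose $\lambda_\eps$ so that $\gamma$ is neutral. We have
\[
4\pi\int\chi_\eps^2(\rho_\per-m)=-\int V\Delta\chi_\eps^2=O(\eps^{-1}),\qquad\eps^3\int G^2\to n\int_\Omega\eta^2>0,
\]
so that $\lambda_\eps=O(\eps^2)$. Hence $0\le\gamma\le\chi_\eps^2+\eta_\eps^2=1$ for small $\eps$. The kinetic energy satisfies $\Tr(-\Delta\gamma)\le\|\nabla(\chi_\eps\psi_\per)\|^2+C\|G\|_{H^1}^2$. Next,
\[
\dv E_\gamma=\dv\big(-\chi_\eps^2\nabla V+V\nabla\chi_\eps^2\big)-V\Delta\chi_\eps^2+4\pi\lambda_\eps G^2,
\]
and the last two terms are $O(\eps^{-1/2})$ in $L^{6/5}$. Since $E_\gamma$ is a gradient, the Sobolev inequality gives $\|E_\gamma\|\le\|\chi_\eps^2\nabla V\|+O(\eps^{-1/2})$. Therefore $\limsup\eps^3I_\eps\le|\Omega|e_\per+C\sigma$. The cut-off being arbitrary,
\begin{equation}\label{eq:upper}
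\limsup_{\eps\to0}\eps^3\cE_\eps(\gamma_\eps)\le|\Omega|e_\per .
\end{equation}

\paragraph{Lower bound.}
Write $\kappa=\sqrt{\gamma_\eps}$, $u=u^0_\eps$, $\rho=|u|^2$, $E=E_{\gamma_\eps}$, $H_{\rm F}=H-\epsF$ and $U=\chi_\eps^2(V-\epsF)$. Gauss's law and the IMS localization formula give
\begin{align*}
\frac1{8\pi}\|E\|^2&=\frac1{8\pi}\|E+\nabla U\|^2+\int U(\rho-m)-\frac1{8\pi}\|\nabla U\|^2,\\
\|\nabla u\|^2&=\|\nabla(\chi_\eps u)\|^2+\|\nabla(\eta_\eps u)\|^2+O(\eps^{-1}).
\end{align*}
Let $d=\chi_\eps\kappa-P\chi_\eps$. Then $P^\perp d=P^\perp\chi_\eps\kappa$ and $Pd=-P\chi_\eps(1-\kappa)$. We use the Pauli principle in the form $\kappa^2+(1-\kappa)^2\le1$, which is a variant of an inequality of~\cite{BBHS}. In Hilbert-Schmidt norms,
\begin{align*}
\frac12\|\nabla(\chi_\eps u)\|^2+\int U\rho&=\big\||H_{\rm F}|^{1/2}P^\perp\chi_\eps\kappa\big\|^2-\big\||H_{\rm F}|^{1/2}P\chi_\eps\kappa\big\|^2\\
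&\ge\big\||H_{\rm F}|^{1/2}d\big\|^2-\big\||H_{\rm F}|^{1/2}P\chi_\eps\big\|^2 .
\end{align*}
The terms which do not involve $\gamma_\eps$ have a limit:
\begin{multline*}
-\eps^3\Big(\big\||H_{\rm F}|^{1/2}P\chi_\eps\big\|^2+\int Um+\frac1{8\pi}\|\nabla U\|^2\Big)\\
\longrightarrow\int\chi^2\fint\Big(\frac12|\nabla\psi_\per|^2+(V-\epsF)(\rho_\per-m)\Big)-\frac1{8\pi}\int\chi^4\fint|\nabla V|^2 .
\end{multline*}
Since $\fint(V-\epsF)(\rho_\per-m)=\frac1{4\pi}\fint|\nabla V|^2$, this limit is at least $(|\Omega|-\sigma)e_\per$. Comparing with~\eqref{eq:upper}, we obtain
\begin{equation}\label{eq:coercive}
\limsup_{\eps\to0}\eps^3\Big(\|E+\nabla U\|^2+\|\nabla(\eta_\eps u)\|^2+\big\||H_{\rm F}|^{1/2}d\big\|^2\Big)\le C\sigma .
\end{equation}
This proves the estimate on the field, because $\|\nabla\chi_\eps^2\|=O(\eps^{-1/2})$.

\paragraph{The $H^1$ estimate.}
We decompose
\[
u-\chi_\eps\psi_\per=\eta_\eps(\eta_\eps u)+\chi_\eps d+\chi_\eps[P,\chi_\eps]+(\chi_\eps^2-\chi_\eps)\psi_\per
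\]
and estimate $\limsup\eps^3\|\cdot\|_{H^1}^2$ for each term. The last one contributes at most $C\sigma$. So does the first one, by~\eqref{eq:coercive} and because neutrality gives
\[
\|\eta_\eps u\|^2=\int\eta_\eps^2m_\eps+\frac1{4\pi}\la E,\nabla\chi_\eps^2\ra=\|G\|^2+O(\eps^{-2}).
\]
For the second term, we use $1-\Delta\le C\big(1_{\{|H_{\rm F}|\le\delta\}}+\delta^{-1}|H_{\rm F}|\big)$, valid for $0<\delta\le1$, and $\|1_{\{|H_{\rm F}|\le\delta\}}d\|\le2\|1_{\{|H_{\rm F}|\le\delta\}}\chi_\eps\|$. The contribution is at most $C(\mathcal N(\delta)+\sigma/\delta)$, where $\mathcal N(\delta)$ is the trace per unit volume of $1_{\{|H_{\rm F}|\le\delta\}}$. As $\epsF$ is not an eigenvalue, $\mathcal N(\delta)\to0$ when $\delta\to0$. We take $\delta=\sqrt\sigma$.

Finally, the kernel of $[P,\chi_\eps]$ is $P(x,x')(\chi(\eps x')-\chi(\eps x))$. For fixed $z=x'-x$, its support in $x$ meets $O(\eps^{-3})$ cells. Hence, with a constant depending on $\chi$,
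\[
\eps^3\|[P,\chi_\eps]\|_{H^1}^2\le C_\chi\int_{\Gamma\times\R^3}\big(|P|^2+|\nabla_xP|^2\big)(x,x+z)\,\big(\eps+\min(1,\eps|z|)\big)^2dx\,dz,
\]
which tends to zero by dominated convergence. The result follows with $\omega_0(\sigma)=C(\mathcal N(\sqrt\sigma)+\sqrt\sigma)$.\qed

\subsection{Proof of Proposition~\ref{prop:cell}}

Let $\xi(t)=\int_0^ta\,ds$ and $\widetilde\psi(t,y)=\psi(t,y+\xi(t))$. Equation~\eqref{eq:cell} becomes
\begin{equation}\label{eq:KH}
\ri\partial_t\widetilde\psi=-\frac12\Delta\widetilde\psi+\widetilde V\widetilde\psi,\qquad\widetilde V=\cG|\widetilde\psi|^2-(\cG m)(\cdot+\xi(t)).
\end{equation}
The path now appears only as a translation of the smooth function $\cG m$, and this changes none of its norms. The product estimates in $H^k$, $k\ge2$, give a unique local solution by contraction. The mass $\fint|\widetilde\psi|^2=n$ is conserved. The quantity $e(t)=\fint\big(\frac12|\nabla\widetilde\psi|^2+\frac1{8\pi}\big|\nabla\cG|\widetilde\psi|^2\big|^2\big)$ satisfies
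\[
\frac{de}{dt}=\fint\re(\widetilde\psi,p\widetilde\psi)\cdot(\nabla\cG m)(\cdot+\xi)\le\|\nabla\cG m\|_\infty\sqrt{2ne}.
\]
This bounds the $H^1_\#$ norm independently of $a$. For $k\ge2$, we have
\[
\|\widetilde V\widetilde\psi\|_{H^k_\#}\le C\big(1+\big\||\widetilde\psi|^2\big\|_{H^{k-2}(\Gamma)}\big)\|\widetilde\psi\|_{H^k_\#}\le C\big(1+\|\widetilde\psi\|^2_{H^{k-1}_\#}\big)\|\widetilde\psi\|_{H^k_\#},
\]
where $H^1\subset L^4$ is used for $k=2$. Duhamel's formula, Gronwall's lemma and induction on $k$ give global existence and the first bound in~\eqref{eq:cellbounds}.

On bounded sets of $H^k_\#$, the nonlinearity in~\eqref{eq:KH} is Lipschitz in $(\widetilde\psi,\xi)$, uniformly for $\xi\in\R^3$. Therefore $\|\widetilde\psi(t)-\widetilde\psi'(t)\|_{H^k_\#}\le C\int_0^t|\xi-\xi'|$. Undoing the translation costs at most $C|\xi(t)-\xi'(t)|$, by the bound in $H^{k+1}_\#$. This proves the second estimate in~\eqref{eq:cellbounds}.

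The nonlinearity is smooth in $(\widetilde\psi,\xi)$, and the linearized integral equation is of Volterra type, hence invertible. By the implicit function theorem, $\widetilde\psi$ depends smoothly on $\xi\in C^0([0,T])$. As this holds for all $k$, it also holds for $\psi$.

The estimates on $J[a]=na+\fint\re(\psi,p\psi)$ follow from~\eqref{eq:cellbounds}. Finally, $\psi[0](t)=\rme^{-\ri tH}\psi_\per$. The corresponding density matrix $P$ has a real kernel, so that $J[0]=0$.\qed

\subsection{Proof of Proposition~\ref{prop:linear}}

For $\im\omega>0$, the operators $S_\omega$ and $\Lambda S_\omega$ are bounded and analytic. For $\mu\ge0$,
\[
\im\frac{2\omega\mu}{\mu^2-\omega^2}=\mu\im\Big(\frac1{\mu-\omega}-\frac1{\mu+\omega}\Big)\ge0 .
\]
Hence $\im(\omega C_\omega)\ge\im\omega$, and $C_\omega$ is invertible.

Let $\psi_1$, $\rho_1$ and $j_1$ be the derivatives at $\lambda=0$ of $\psi[\lambda a]$, $\varrho[\lambda a]$ and $J[\lambda a]-\lambda na$. They exist by Proposition~\ref{prop:cell}, and
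\[
\psi_1(t)=-\ri\int_0^t\rme^{-\ri(t-s)H}O_s\,\rme^{-\ri sH}\psi_\per\,ds,\qquad O_s=a(s)\cdot p+\cG\rho_1(s).
\]
Let $O$ be a real periodic function or a component of $p$. Right multiplication by $\rme^{\ri tH}$ is unitary on $L^2_\#$. The derivative of $\fint(\psi,O\psi)$ is therefore
\[
2\int_0^t\im\big\la OP,\rme^{-\ri(t-s)H}O_sP\,\rme^{\ri(t-s)H}\big\ra_{L^2_\#}ds=2\int_0^t\im\big\la P^\perp OP,\rme^{-\ri(t-s)\Lambda}P^\perp O_sP\big\ra_{L^2_\#}ds .
\]
Indeed, the remaining block is the inner product of two self-adjoint operators, which is real. With $f=\cG^{1/2}\rho_1$, we have $P^\perp O_sP=\cT f(s)-\ri\cQ a(s)$. The kernels of $\cT f$ and $\cQ a$ are real, and $\Lambda$ commutes with complex conjugation. Hence
\begin{align*}
f(t)&=-2\int_0^t\cT^*\Big(\sin((t-s)\Lambda)\,\cT f(s)+\cos((t-s)\Lambda)\,\cQ a(s)\Big)ds,\\
j_1(t)&=2\int_0^t\cQ^*\Big(\cos((t-s)\Lambda)\,\cT f(s)-\sin((t-s)\Lambda)\,\cQ a(s)\Big)ds .
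\end{align*}
The first line is a Volterra equation with bounded, strongly continuous kernels. Solving it by iteration gives $j_1=K\star a$, with $K$ continuous and exponentially bounded. The transforms of $\sin(t\Lambda)$ and $\cos(t\Lambda)$ are $\Lambda S_\omega$ and $-\ri\omega S_\omega$. Thus $\widehat f=2\ri\omega C_\omega^{-1}\cT^*S_\omega\cQ\widehat a$, and
\[
\widehat K(\omega)=-2\cQ^*\Lambda S_\omega\cQ+4\omega^2\cQ^*S_\omega\cT C_\omega^{-1}\cT^*S_\omega\cQ .
\]
This gives~\eqref{eq:epsM}.

Assume now that there is a gap, so that $\Lambda\ge g$ and exactly $Z$ bands are filled. Let $(\epsilon_{l,q},u_{l,q})$ be the eigenpairs of $\frac12(p+q)^2+V_\per$ on the periodic functions in $L^2(\Gamma)$. The sum $\sum_{l\le Z}\epsilon_{l,q}$ is smooth and periodic in $q$. Its second derivative in the direction $k\in\R^3$ is
\[
Z|k|^2-2\sum_{l\le Z<l'}\frac{|\la u_{l',q},k\cdot\nabla u_{l,q}\ra_{L^2(\Gamma)}|^2}{\epsilon_{l',q}-\epsilon_{l,q}},
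\]
and has mean zero over the Brillouin zone. This is the classical sum rule $n=2\cQ^*\Lambda^{-1}\cQ$. Since $\Lambda^{-1}-\Lambda S_\omega=-\omega^2\Lambda^{-1}S_\omega$, we obtain~\eqref{eq:AW}. For real $|\omega|<g$, the operator $S_\omega$ is bounded and $C_\omega\ge1$.

It remains to compare with~\cite{CS}. In the Bloch basis, $\Lambda$ is the multiplication by $\epsilon_{l',q}-\epsilon_{l,q}$, and $\cT^*X$ is $\cG^{1/2}$ applied to the density of $X$. In the notation of \cite[Section~5.11]{CS}, this gives
\[
L(\omega)=8\pi\cQ^*\Lambda^{-1}S_\omega\cQ,\qquad C(\omega)=C_\omega,\qquad P_0b_k=-2\ri\sqrt{4\pi/|\Gamma|}\;\cT^*S_\omega\cQ k .
\]
The permittivity is defined there by $k^T\epsM k=|k|^2+k^TLk-\la P_0b_k,C^{-1}P_0b_k\ra_{L^2(\Gamma)}$, which is~\eqref{eq:AW}.\qed

\subsection{Proof of Proposition~\ref{prop:exist}}

Here $\eps$ is fixed. Let $S$ be the convolution with $\delta^{-3}\varphi(\cdot/\delta)$, where $\varphi$ is an even smooth probability density supported in the unit ball. We replace $(A,\phi)$ by $(SA,S\phi)$ in the Schr\"odinger equation, in $j$ and in the kinetic energy. We replace $(\rho,j)$ by $(S\rho,Sj)$ in the field equations, and $u^0_\eps$ by $Su^0_\eps$. This is a model with extended charges, as in~\cite{LS}.

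For potentials which are bounded together with all their spatial derivatives, the linear Schr\"odinger equation propagates every $H^k$ norm. The $L^2$ distance between two solutions is controlled by the time integral of the $W^{1,\infty}$ distance between the potentials. Conversely, on bounded sets of $H^1$, the maps $u\mapsto S\rho$ and $u\mapsto Sj$ are Lipschitz from $L^2$ to every $W^{k,1}$. (For $Sj$, move the derivative of the difference onto the other factor and onto $S$.) The potential $A$ solves a linear wave equation whose source is the divergence-free part of $Sj+j_\ext$. Picard iteration therefore gives a local solution which is smooth in $x$. It conserves $\|u\|$ and satisfies~\eqref{eq:energy} with equality. This bounds $\|\partial_tA\|$, hence $\|A\|$ and all the $W^{k,\infty}$ norms of $SA$ and $S\phi$. The solution is thus global.

Let $\pi_k$ denote the components of $p_{SA}$, and set
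\[
\Sigma_{kl}=\re(\pi_ku,\pi_lu)-\frac1{4\pi}\Big(E_kE_l+B_kB_l-\frac{\delta_{kl}}2(|E|^2+|B|^2)\Big).
\]
Adding the momentum balances of the electrons and of the field, we find
\begin{multline}\label{eq:stress}
\partial_t\Big(j+\frac{E\times B}{4\pi c}\Big)+\dv\Sigma-\frac14\nabla\Delta\rho=(m_\eps-\nu_\eps)E-c^{-1}j_\ext\times B\\
+\big(\rho\,SE-(S\rho)E\big)+c^{-1}\big(j\times SB-(Sj)\times B\big).
\end{multline}
We have $\int|\Sigma|\le2\cE$ and $\int|E\times B|\le4\pi\cE$, where matrices carry the Euclidean norm. By the diamagnetic and Sobolev inequalities, $\rho$ and $j$ are bounded in $L^{3/2}$ uniformly in $\delta$. Young's inequality gives
\[
\|S(bf)-bSf\|\le\delta\|\nabla b\|_\infty\|\delta^{-3}\varphi(\cdot/\delta)\|_{L^{6/5}}\|f\|_{L^{3/2}}\le C\delta^{1/2}\|\nabla b\|_\infty\|f\|_{L^{3/2}} .
\]
The second line of~\eqref{eq:stress}, tested against $b$, is therefore $O(\delta^{1/2})$. So \eqref{eq:momentum} holds up to this error.

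We now let $\delta\to0$. On bounded time intervals, $A$ is bounded in $H^1$, $\partial_tA$ in $L^2$, and $u$ in $L^2\cap L^6$. Since $pu=p_{SA}u-(SA)u$, the function $u$ is bounded in $H^1$. Consequently $\partial_tu$ and $\partial_tE$ are bounded in $H^{-1}$. Each component of $u$ in a fixed orthonormal basis of $\gh$ has a conserved $L^2$ norm, so the tails in this basis are uniformly small. By the Arzel\`a-Ascoli and Rellich theorems, a subsequence of $(u,A)$ converges in $C^0_{\rm loc}(\R_+,L^r_{\rm loc})$ for all $2\le r<6$. Along it, $p_{SA}u$, $E$ and $B$ converge weakly in $L^2$ at each time, and $\phi$ converges locally uniformly. This suffices to pass to the limit in the equations and in~\eqref{eq:momentum}. The function $\overline\cE$ converges locally uniformly, and \eqref{eq:energy} follows by lower semicontinuity.\qed

\subsection{Proof of Proposition~\ref{prop:macro} and Corollary~\ref{cor:weak}}
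\label{sec:macroproof}

The operator $\mathcal C=\curl\curl$ is self-adjoint and non-negative on $L^2$, and it commutes with $\Pi$. Equation~\eqref{eq:macro} is equivalent to
\[
a(t)=-4\pi\int_0^t\frac{\sin((t-s)\sqrt{\mathcal C})}{\sqrt{\mathcal C}}\,\Pi\big(1_\Omega J[a]+J_\ext\big)(s)\,ds .
\]
By~\eqref{eq:Lip}, $\|J[a](t)-J[a'](t)\|\le C_T\sup_{s\le t}\|a(s)-a'(s)\|$ for $t\le T$. Picard iteration therefore converges in $C^0([0,T],L^2)$ for every $T$. The same formula shows that $\partial_ta$ and $\curl a$ are continuous in $L^2$, and that $\Pi a=a$.

Let $a_\lambda$ be the solution with source $\lambda J_\ext$. Let $a^{\rm lin}$ be the solution of~\eqref{eq:macro} with $J_1$ in place of $J$; it grows at most exponentially. We write
\[
\lambda^{-1}J[a_\lambda]-J_1[a^{\rm lin}]=\lambda^{-1}\big(J[a_\lambda]-J[\lambda a^{\rm lin}]\big)+\big(\lambda^{-1}J[\lambda a^{\rm lin}]-J_1[a^{\rm lin}]\big).
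\]
The first term is bounded in $L^2$ by $C_T\sup_{s\le t}\|\lambda^{-1}a_\lambda-a^{\rm lin}\|$. The second tends to zero in $L^2((0,T)\times\R^3)$, by Proposition~\ref{prop:linear}, \eqref{eq:Lip} and dominated convergence. Gronwall's lemma gives the convergence of the fields. For the limit, $\widehat\sE=-\ri\omega\widehat a^{\rm lin}$, so that $\widehat\sD=\big(1-4\pi1_\Omega\,\omega^{-2}(n+\widehat K)\big)\widehat\sE$.\qed

\subsection{Proof of Theorem~\ref{thm:main}}

We fix $T$ and drop the index $\eps$ from the microscopic solution. The proof has four steps. We build smooth two-scale approximations, choose a gauge adapted to them, estimate the relative energy, and pass to the limit.

\subsubsection{Two-scale approximations}

\begin{lemma}\label{lem:smooth}
There are cut-offs $\chi_k$ with $\sigma(\chi_k)\to0$, and fields $a_k\in C_c^\infty([0,T]\times\R^3)$ with $a_k(0)=\partial_ta_k(0)=0$, such that
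\begin{enumerate}
\item $(a_k,\partial_ta_k,\curl a_k)\to(a,\partial_ta,\curl a)$ in $C^0([0,T],L^2)$;
\item $\Pi r_k\to0$ in $L^2((0,T)\times\R^3)$, where $r_k=\partial_t^2a_k+\curl\curl a_k+4\pi\big(\chi_k^2J[a_k]+J_\ext\big)$;
\item in case {\rm(H)}, $a_k$ is the gradient of a function in $C_c^\infty([0,T]\times\R^3)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Approximate the right-hand side of~\eqref{eq:macro} in $L^2((0,T)\times\R^3)$ by test functions $f_k$. In case (H), take them to be gradients of test functions. Solve $\partial_t^2a_k+\curl\curl a_k=f_k$ with zero initial data. The solution is smooth, and it has compact support by finite speed of propagation. The first assertion follows from Duhamel's formula. The second then follows from~\eqref{eq:Lip}, for any cut-offs with $\sigma(\chi_k)\to0$.
\end{proof}

We fix $k$ until the last step, and write $\chi=\chi_k$ and $r=r_k$. It is essential to distinguish two kinds of constants. \emph{Constants denoted by $C$ are independent of $k$ and $\eps$. Constants hidden in the symbols $O(\cdot)$ and $\cO(\cdot)$ may depend on $k$.} We always assume that $\eps$ is small enough, depending on $k$.

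A family of functions on $[0,T]\times\R^3$ is called \emph{regular} if it is supported in a ball of radius $O(\eps^{-1})$ and each of its derivatives in $(t,x)$ is bounded uniformly in $\eps$. We write $f=\cO(\eps)$ if $f/\eps$ is regular. A regular family has $L^2$ norm $O(\eps^{-3/2})$.

Let $\psi_k(t,X,y)$, $V_k(t,X,y)$, $\varrho_k(t,X,y)$ and $\gj_k(t,X,y)$ be the cell quantities driven by $a_k(\cdot,X)$. They are smooth in all variables, by Proposition~\ref{prop:cell} and equation~\eqref{eq:cell}. We introduce the regular families
\begin{gather*}
b=a_k(t,\eps x),\qquad v=\chi_\eps\psi_k(t,\eps x,x),\qquad W=\chi_\eps^2V_k(t,\eps x,x),\\
E'=\partial_tb-\nabla W,\qquad B'=-(\curl a_k)(t,\eps x),\qquad\rho'=|v|^2,\qquad j_v=\re(v,pv),\qquad j'=j_v+\rho'b,
\end{gather*}
and the operators
\[
\partial_b=\partial_t+b\cdot\nabla,\qquad h=\frac12p^2+W .
\]
Note that $\nabla b$ and $\curl E'$ are $\cO(\eps)$. In case (M), $\partial_tB'=-c\curl E'$. In case (H), $B'=0$ and $E'$ is the gradient of a test function.

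\begin{lemma}\label{lem:consistency}
The following properties hold.
\begin{enumerate}
\item $\|v(t)\|_{W^{3,\infty}}+\|\nabla W(t)\|_\infty\le C$.
\item The regular family $R=\ri\partial_bv-hv$ satisfies $\limsup_{\eps\to0}\eps^3\sup_t\|R\|_{H^2}^2\le C\sigma(\chi)$.
\item $\dv E'=4\pi(\rho'-\chi_\eps^2m)+\cO(\eps)$.
\item There is a regular family $M$ such that
\[
Y:=\partial_tE'-c\curl B'+4\pi(j'+j_\ext)=r(t,\eps x)+\curl M+\cO(\eps).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
An $x$-derivative which falls on the slow variable produces a term $\cO(\eps)$. The first assertion thus follows from~\eqref{eq:cellbounds}, whose constant does not depend on the path. Equation~\eqref{eq:cell} gives $R=\chi_\eps(1-\chi_\eps^2)(V_k\psi_k)(t,\eps x,x)+\cO(\eps)$, whence the second assertion. The third one is the Poisson equation for $V_k$.

For the last assertion, we have $\partial_t\varrho_k+\dv_y\gj_k=0$. The periodic field $-\partial_t\nabla_yV_k+4\pi(\gj_k-J[a_k])$ is therefore divergence-free in $y$, and it has mean zero. Hence it equals $\curl_yM_0$ for some $M_0(t,X,y)$ which is smooth, and periodic in $y$. Since $j'=\chi_\eps^2\gj_k(t,\eps x,x)+\cO(\eps)$, we may take $M=\chi_\eps^2M_0(t,\eps x,x)$.
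\end{proof}

\subsubsection{The co-moving gauge}

Proposition~\ref{prop:gs}, inequality~\eqref{eq:energy} and Gronwall's lemma show that $\overline\cE\le C\eps^{-3}$ on $[0,T]$. Hence
\begin{equation}\label{eq:apriori}
\|u\|+\|p_Au\|+\|E\|+\|B\|\le C\eps^{-3/2},\qquad\|\rho\|_{L^1}+\|j\|_{L^1}\le C\eps^{-3},\qquad\|\curl A\|\le C\eps^{-1/2}.
\end{equation}
We write $f_1\approx f_2$ if $\int_0^t(f_1-f_2)\,ds=O(\eps^{-2})$ uniformly for $t\le T$. Likewise, $\frac{d}{dt}\Phi\approx f$ means that $\Phi(t)-\Phi(0)-\int_0^tf\,ds=O(\eps^{-2})$. For example, the pairing of an $\cO(\eps)$ family with a function of size $O(\eps^{-3/2})$ in $L^2$, or $O(\eps^{-3})$ in $L^1$, is $\approx0$. For every regular family $M$,
\begin{equation}\label{eq:curl}
\la E,\curl M\ra\approx0,\qquad\la E',\curl M\ra\approx0 .
\end{equation}
Indeed, $\la E,\curl M\ra=\frac d{dt}\la\curl A,M\ra-\la\curl A,\partial_tM\ra$ and $\la E',\curl M\ra=\la\curl E',M\ra$.

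Let $\theta$ be the solution of the transport equation
\[
\partial_b\theta=\phi+b\cdot A-\frac12|b|^2-W,\qquad\theta(0)=0 .
\]
The right-hand side is bounded in time with values in $L^6$, and its gradient is bounded with values in $L^2$. Integrating along the flow of $b$, we see that $\nabla\theta\in C^0([0,T],L^2)$ and that $\theta,\partial_t\theta\in L^\infty((0,T),L^2_{\rm loc})$. We set
\[
\alpha=A-\nabla\theta-b,\qquad F=E-E',
\]
and \emph{from now on we write $u$ for $\rme^{\ri\theta}u$}. The new potentials are $b+\alpha$ and
\begin{equation}\label{eq:gauge}
\phi-\partial_t\theta=W-b\cdot\alpha-\frac12|b|^2 .
\end{equation}
The quantities $E$, $B$, $\rho$ and $j$ are unchanged. The function $p_Au$ becomes $(p_\alpha+b)u$, where $p_\alpha=p+\alpha$. In particular, $\|p_\alpha u\|=O(\eps^{-3/2})$.

\begin{lemma}\label{lem:gauge}
We have $\alpha(0)=0$, $\|\alpha\|=O(\eps^{-3/2})$ and $\|\partial_b\alpha-F\|=O(\eps^{-1/2})$. Moreover, for every regular $\gh$-valued family $f$,
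\begin{equation}\label{eq:weak}
\frac d{dt}\re\la f,u\ra\approx\re\la(\partial_b+\ri h)f,u\ra+\frac12\im\big(\la pf,\alpha u\ra+\la\alpha f,p_\alpha u\ra\big).
\end{equation}
\end{lemma}

\begin{proof}
Writing $E$ in terms of the new potentials gives $\partial_t\alpha=F-\nabla(b\cdot\alpha)-\frac12\nabla|b|^2$ in the sense of distributions. Equivalently,
\[
\partial_b\alpha=F-\sum_i(\alpha_i+b_i)\nabla b_i-b\times\curl\alpha .
\]
Here $\nabla b=\cO(\eps)$, and $\curl\alpha=\curl A-\curl b$ has norm $O(\eps^{-1/2})$. This is a transport equation with a smooth velocity and a source in $L^2$, so it can be integrated along the flow. Gronwall's lemma gives the bound on $\alpha$, and the bound on $\partial_b\alpha-F$ follows.

The function $\rme^{-\ri\theta}f$ belongs to $L^\infty(H^1)\cap W^{1,\infty}(L^2)$, so it can be used as a test function in~\eqref{eq:schr}. In the new gauge, this gives
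\[
\frac d{dt}\la f,u\ra=\la\partial_tf,u\ra-\frac\ri2\la(p_\alpha+b)f,(p_\alpha+b)u\ra-\ri\la f,(\phi-\partial_t\theta)u\ra .
\]
We expand the second term and integrate by parts in $\la bf,p_\alpha u\ra$. By~\eqref{eq:gauge}, the terms $b\cdot\alpha$ and $|b|^2$ cancel, and we obtain
\[
\frac d{dt}\la f,u\ra=\Big\la\Big(\partial_b+\frac12\dv b\Big)f,u\Big\ra-\frac\ri2\la p_\alpha f,p_\alpha u\ra-\ri\la Wf,u\ra .
\]
To conclude, use $\dv b=\cO(\eps)$ and $\la p_\alpha f,p_\alpha u\ra=\la p^2f,u\ra+\la pf,\alpha u\ra+\la\alpha f,p_\alpha u\ra$.
\end{proof}

\subsubsection{The relative energy inequality}

Let $w=u-v$ and $z=p_\alpha u-pv$. The distance between the solution and its approximation is measured by
\[
N^2=\|w\|^2+\|z\|^2+\|\alpha\|^2+\|F\|^2+\|B-B'\|^2 .
\]

\begin{lemma}\label{lem:stability}
For all $t\le T$,
\[
N(t)^2\le CN(0)^2+C\int_0^t\big(N^2+q^2\big)\,ds+O(\eps^{-2}),
\]
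where $q^2=\|R\|_{H^2}^2+\|(\chi_\eps^2m-m_\eps)b\|^2+\eps^{-3}\|\Pi r\|^2$.
\end{lemma}

\begin{proof}
We define the relative energy by
\[
\cH=\frac12\|z\|^2+\re\la\alpha w,pv\ra+\frac1{8\pi}\big(\|F\|^2+\|B-B'\|^2\big).
\]
Set $\zeta=p^2v$. Expanding the squares, and using $\la p_\alpha u,pv\ra=\la u,\zeta\ra+\la\alpha u,pv\ra$, we find $\cH=\cE+L_1+L_2+L_3$, where
\begin{align*}
L_1&=-\int b\cdot j+\frac12\int|b|^2\rho,\\
L_2&=-\re\la\zeta,u\ra+\frac12\|pv\|^2-\int\alpha\cdot j_v,\\
L_3&=-\frac1{4\pi}\big(\la E,E'\ra+\la B,B'\ra\big)+\frac1{8\pi}\big(\|E'\|^2+\|B'\|^2\big).
\end{align*}
In each $L_i$, the weak solution is only tested against smooth functions. We compute the three derivatives in turn.

\medskip\noindent\emph{The term $L_1$.}
We apply~\eqref{eq:momentum} to the present field $b$. The right-hand side is $O(\eps^{-2})$, and so are the terms containing $\Delta\dv b$, $\nu_\eps$ and $c^{-1}$. We also use $\partial_t\rho+\dv j=0$. With $j_\alpha=j-\rho b=\re(u,p_\alpha u)$, we get
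\begin{equation}\label{eq:L1}
\frac{dL_1}{dt}\approx-\int\partial_tb\cdot j_\alpha-\int m_\eps\,b\cdot E .
\end{equation}

\medskip\noindent\emph{The term $L_2$.}
We have $(\partial_b+\ri h)v=-\ri R$. Commuting $\partial_b$ with $p$ produces terms $\cO(\eps)$. Hence
\begin{align*}
(\partial_b+\ri h)\zeta&=-\ri p^2R-p\cdot(v\nabla W)-\nabla W\cdot pv+\cO(\eps),\\
\partial_bj_v&=-\rho'\nabla W+\frac12\im\big((v,p\zeta)+(pv,\zeta)\big)+R_1+\cO(\eps),
\end{align*}
where $R_1=\im\big((v,pR)+(pv,R)\big)$. Since $\dv b=\cO(\eps)$, the derivative of an integral may be computed, up to $\approx$, by applying $\partial_b$ to the integrand. Lemma~\ref{lem:gauge} then yields
\begin{align*}
\frac d{dt}\re\la\zeta,u\ra&\approx-\im\la p^2R,u\ra-\re\la v\nabla W,p_\alpha u\ra-\re\la u\nabla W,pv\ra+\re\la v\nabla W,\alpha u\ra\\
&\qquad+\frac12\im\big(\la p\zeta,\alpha u\ra+\la\alpha\zeta,p_\alpha u\ra\big),\\
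\frac d{dt}\frac12\|pv\|^2&\approx-\im\la p^2R,v\ra-\re\la v\nabla W,pv\ra,\\
\frac d{dt}\int\alpha\cdot j_v&\approx\int F\cdot j_v-\re\la v\nabla W,\alpha v\ra-\frac12\im\big(\la p\zeta,\alpha v\ra+\la\alpha\zeta,pv\ra\big)+\int\alpha\cdot R_1 .
\end{align*}
We combine these relations, and we add and subtract $\int j_\alpha\cdot\nabla W=\re\la u\nabla W,p_\alpha u\ra$. This gives
\begin{equation}\label{eq:L2}
\frac{dL_2}{dt}\approx\int j_\alpha\cdot\nabla W-\int F\cdot j_v+\mathcal S,
\end{equation}
where
\[
\mathcal S=-\re\la w\nabla W,z\ra-\re\la v\nabla W,\alpha w\ra-\frac12\im\big(\la p\zeta,\alpha w\ra+\la\alpha\zeta,z\ra\big)+\im\la p^2R,w\ra-\int\alpha\cdot R_1 .
\]
By the first assertion of Lemma~\ref{lem:consistency}, $|\mathcal S|\le C(N^2+q^2)$.

\medskip\noindent\emph{The term $L_3$.}
We test~\eqref{eq:ampere} against $E'$, which is allowed in both cases. In case (M), we also test $\partial_tB=-c\curl E$ against $B'$. We then use the corresponding equations for $(E',B')$. The terms containing $c$ cancel, and
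\begin{equation}\label{eq:L3}
\frac{dL_3}{dt}=\int j\cdot E'+\int j'\cdot F+\int j_\ext\cdot E-\frac1{4\pi}\la F,Y\ra .
\end{equation}
In case (H), $F$ is a gradient, so $\Pi F=F$ in both cases. By~\eqref{eq:curl} and Lemma~\ref{lem:consistency},
\begin{equation}\label{eq:Y}
\la F,Y\ra\approx\la F,(\Pi r)(t,\eps\,\cdot)\ra .
\end{equation}

\medskip\noindent\emph{Summation.}
We add \eqref{eq:energy}, \eqref{eq:L1}, \eqref{eq:L2} and~\eqref{eq:L3}, and we use
\[
j\cdot E'=j_\alpha\cdot\partial_tb-j_\alpha\cdot\nabla W+\rho\,b\cdot E',\qquad j'\cdot F=j_v\cdot F+\rho'\,b\cdot F .
\]
The terms containing $j_\ext$, $j_\alpha$ and $j_v$ cancel. What remains is
\begin{equation}\label{eq:sum}
\cH(t)-\cH(0)\le\int_0^t\Big(\mathcal S+\mathcal A-\frac1{4\pi}\la F,Y\ra\Big)ds+O(\eps^{-2}),
\end{equation}
where
\[
\mathcal A=\int b\cdot\big((\rho-m_\eps)E'+(\rho'-m_\eps)F\big).
\]

The term $\mathcal A$ contains the drift $b$, on which we have no uniform pointwise bound. We show that it is negligible away from the surface. Gauss's law gives $4\pi(\rho-m_\eps)=\dv E+\cO(\eps)$. Together with the third assertion of Lemma~\ref{lem:consistency}, this yields
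\[
4\pi\mathcal A\approx\Big\la E-\frac12E',\;b\dv E'-\nabla(b\cdot E')\Big\ra+4\pi\int(\chi_\eps^2m-m_\eps)\,b\cdot F .
\]
Since $\nabla b$ and $\curl E'$ are $\cO(\eps)$,
\[
b\dv E'-\nabla(b\cdot E')=b\dv E'-(b\cdot\nabla)E'+\cO(\eps)=\curl(b\times E')+\cO(\eps).
\]
By~\eqref{eq:curl}, we conclude that $\mathcal A\approx\int(\chi_\eps^2m-m_\eps)\,b\cdot F$. With \eqref{eq:Y} and~\eqref{eq:sum}, this proves
\begin{equation}\label{eq:H}
\cH(t)\le\cH(0)+C\int_0^t(N^2+q^2)\,ds+O(\eps^{-2}).
\end{equation}

\medskip\noindent\emph{The terms $\|w\|$ and $\|\alpha\|$.}
We use \eqref{eq:weak} with $f=v$, the conservation of $\|u\|$, and the identity $\im\big(\la pv,\alpha v\ra+\la\alpha v,pv\ra\big)=0$. With Lemma~\ref{lem:gauge} for $\alpha$, we obtain
\[
\frac d{dt}\frac12\|w\|^2\approx\im\la R,w\ra-\frac12\im\big(\la pv,\alpha w\ra+\la\alpha v,z\ra\big),\qquad\frac d{dt}\frac12\|\alpha\|^2\approx\la\alpha,F\ra .
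\]
Both right-hand sides are bounded by $C(N^2+q^2)$. Let $C_0\ge1$ be a bound on $\|pv\|_\infty$ which is independent of $k$. Then $\cH+C_0(\|w\|^2+\|\alpha\|^2)$ lies between $C^{-1}N^2$ and $CN^2$, and it also satisfies~\eqref{eq:H}. The lemma follows.
\end{proof}

\subsubsection{Passage to the limit}

At time zero, $\theta$, $b$, $\partial_tb$, $\alpha$, $B$ and $B'$ vanish. Therefore
\[
N(0)^2=\|u^0_\eps-\chi_\eps\psi_\per\|_{H^1}^2+\|E_{\gamma_\eps}+\nabla(\chi_\eps^2V_\per)\|^2,
\]
which is the quantity estimated in Proposition~\ref{prop:gs}. The function $\chi_\eps^2m-m_\eps$ is bounded by $\|m\|_\infty$. It vanishes where $\chi_\eps=1$, and also at distance larger than $C$ from $\eps^{-1}\Omega$. Since $|\partial\Omega|=0$, Lemmas~\ref{lem:consistency} and~\ref{lem:stability} and Gronwall's lemma give
\begin{multline}\label{eq:final}
\limsup_{\eps\to0}\ \eps^3\sup_{t\le T}N(t)^2\\
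\le C\bigg(\omega_0(\sigma(\chi_k))+\sigma(\chi_k)+\int_0^T\!\!\int_{\Omega\setminus\{\chi_k=1\}}|a_k|^2+\int_0^T\|\Pi r_k\|^2\bigg).
\end{multline}
The constant $C$ does not depend on $k$. By Lemma~\ref{lem:smooth}, the right-hand side tends to zero as $k\to\infty$.

The quantity $N$ controls $E-E'$ and $B-B'$ in $L^2$. It also controls the density and the current, because
\[
\rho-\rho'=\re(w,u+v),\qquad j-j'=\re\big(w,(p_\alpha+b)u\big)+\re(v,z)+\re(bv,w).
\]
Indeed, $\|v\|+\|bv\|\le C\eps^{-3/2}$, since the $a_k$ are bounded in $C^0([0,T],L^2)$. With~\eqref{eq:apriori}, we get
\[
\|\rho-\rho'\|_{L^1}+\|j-j'\|_{L^1}\le C\eps^{-3/2}N .
\]

It remains to compare the approximation with the limit. Up to terms $\cO(\eps)$, the functions $E'$, $\rho'$ and $j'$ are the values at $(t,\eps x,x)$ of $\partial_ta_k-\chi_k^2\nabla_yV_k$, $\chi_k^2\varrho_k$ and $\chi_k^2\gj_k$. Let $\delta_k(X)=\int_0^T|a_k-a|(s,X)\,ds+1-\chi_k^2(X)$. For almost every $X\in\Omega$ and all $y$, Proposition~\ref{prop:cell} and the Sobolev inequality give
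\[
|\chi_k^2\nabla_yV_k-\nabla_yV|+|\chi_k^2\varrho_k-\varrho|\le C\delta_k,\qquad|\chi_k^2\gj_k-\gj|\le C|a_k-a|+C(1+|a|)\delta_k .
\]
As $k\to\infty$, $\delta_k\to0$ in $L^2(\Omega)$. The first bound thus tends to zero in $L^2(\Omega)$ and the second in $L^1(\Omega)$, uniformly in $t\le T$. Moreover, $(\partial_ta_k,-\curl a_k)\to(\sE,\sB)$ in $C^0([0,T],L^2)$. Letting first $\eps\to0$ and then $k\to\infty$, we deduce from~\eqref{eq:final} the two limits in the theorem.

Finally, for fixed $k$ and $t$, averaging over the fast variable shows that $E'(t,\cdot/\eps)$ and $j'(t,\cdot/\eps)$ converge weakly in $L^2$ to $\partial_ta_k(t)$ and $\chi_k^2J[a_k](t)$. Letting $k\to\infty$ gives the last assertions of the theorem.\qed

\end{document}
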